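# The Lifetime of a Metastable Phase at the Spinodal of a Long-Range Ising Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how the metastable lifetime of a kinetic Ising ferromagnet with weak long-range forces diverges when the force range $R$ tends to infinity and the field tends to the mean-field spinodal, at any relative rate. The results are proved for the microscopic Glauber dynamic in $d\le3$ dimensions. On the metastable side we establish the Klein–Unger nucleation barrier, with its exact amplitude, and the finite-size crossover from single-droplet to multi-droplet decay. The usual finite-range scaling picture needs two corrections. The field must be measured from a displaced spinodal, and in an infinite system the rounded region is widened by a power of $\ln R$. At the mean-field spinodal itself the lifetime is of order $(R/\ln R)^{2/5}$, $R/(\ln R)^{1/2}$, and $R^{3/2}$ for $d=1$, 2, and 3.

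## 1 Introduction

A magnet in a reversed field, a quenched polymer blend, and an alloy with elastic interactions can all remain for a long time in a phase that is not the equilibrium one. According to mean-field theory this possibility ends abruptly at the spinodal. If the forces have a long but finite range, the spinodal is rounded. One would like to know where the rounding occurs, how wide it is, and how the lifetime behaves on either side.

Rikvold and Gorman [1] present two scaling laws for metastable decay, both based on droplet theory. One gives the dependence of the nucleation rate on the force range near the spinodal of a weak-long-range-force (WLRF) model. The other, formulated for short-range forces, gives the dependence of the lifetime on the system size. Here we prove a single law for the lifetime of a WLRF model as a function of range, field, and size. It shows that the first of the two laws must be modified.

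We measure lengths in units of the force range. The spins $\sigma_x=\pm1$ then occupy the lattice $R^{-1}\mathbb Z^d$, which is either infinite ($L=\infty$) or periodic with side $L$. The Hamiltonian is
$$
\mathcal H=-\tfrac12\sum_{x,z}J_{xz}\sigma_x\sigma_z-H\sum_x\sigma_x . \tag{1}
$$
Here $J_{xx}=0$, $J_{xz}\propto\mathcal J(x-z)$ for $x\ne z$, and $\sum_zJ_{xz}=1$. The function $\mathcal J$ is any fixed, bounded, radially nonincreasing probability density supported in the unit ball. The inverse temperature $\beta>1$ is fixed. In the Glauber dynamic the spin at $z$ flips at the rate
$$
c_z=\tfrac12\left[1-\sigma_z\tanh\beta\big((J\sigma)_z+H\big)\right]. \tag{2}
$$
We start with all spins down and define the lifetime $\tau$ as the first time at which the mean magnetization $m(t)$ reaches zero. The dynamic is attractive, so $m(t)$ is nondecreasing in $t$, in $H$, and in the initial configuration.

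Section 2 recalls earlier work and states our results. In Sec. 3 we construct the coarse-grained field on which the proof rests. Section 4 treats subcritical fluctuations (Sec. 4.1), nucleation (Sec. 4.2), and growth (Sec. 4.3), and combines them into the lifetime (Sec. 4.4). Section 5 contains a summary.

## 2 Droplet Theory near the Spinodal

### 2.1 Earlier Results

The mean-field spinodal and the coefficients of the expansion around it are
$$
m_{\rm sp}=-\sqrt{1-1/\beta},\quad H_{\rm sp}=\frac{\operatorname{artanh}m_{\rm sp}}\beta-m_{\rm sp},\quad b=\beta|m_{\rm sp}|,\quad D=\frac1{2d}\int|x|^2\mathcal J . \tag{3}
$$
Cahn and Hilliard [2] found that the critical droplet becomes wide and shallow as the spinodal is approached. Klein and Unger [3] described it by a cubic field theory, whose free energy in scaled form is
$$
E(v)=\tfrac12Q(v)-\tfrac13\int v^3,\qquad Q(v)=\int\left(|\nabla v|^2+2v^2\right). \tag{4}
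$$
We define $E_*$ through the best constant in the Sobolev inequality on $\mathbb R^d$,
$$
\int|v|^3\le(6E_*)^{-1/2}Q(v)^{3/2}. \tag{5}
$$
Equality is attained by a positive, radial, exponentially decaying solution $v_{\rm c}$ of $\Delta v-2v+v^2=0$ [4]. This is the critical droplet, and it satisfies $Q(v_{\rm c})=\int v_{\rm c}^3=6E_*$ and $E(v_{\rm c})=E_*$. (For $d=1$, $E_*=24\sqrt2/5$.) At a distance $|\lambda|$ from the spinodal field, the predicted barrier is
$$
F_{\rm c}=AR^d|\lambda|^{(6-d)/4},\qquad A=E_*D^{d/2}b^{-(d+2)/4}. \tag{6}
$$

Binder [5] identified $\beta F_{\rm c}\gg1$ as the Ginzburg criterion for this theory. Gorman *et al.* [6] tested the theory by transfer-matrix methods in one dimension. In Ref. [1] the nucleation rate for general $d$ is written as a power of $R$ times a function of $R^{4d/(6-d)}|H-H_{\rm sp}|$. The same variable underlies the later theory of pseudospinodals [7]. Scaling at the spinodal has also been studied for the Curie–Weiss model [8], and by formal and numerical methods for a one-dimensional Langevin equation [9].

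The rigorous results known to us concern other limits. For WLRF models at a *fixed* field, De Masi *et al.* [10] derived the mean-field evolution equation, and Comets [11] treated nucleation by large deviations at fixed $L$. For short-range forces, the factor $1/(d+1)$ in the logarithm of the infinite-volume lifetime was established at low temperatures [12] and, for $d=2$, at weak fields [13]. At the *critical point*, WLRF models converge to the dynamical $\phi^4$ theory, with renormalization appearing as a shift of the critical temperature [14]. Hairer and Weber [15] showed that the counterterms of that theory are absent from its large-deviation rate function. We know of no earlier proof of Eq. (6), or of the lifetime at the spinodal, in the joint limit considered here.

### 2.2 The Lifetime

We define the displaced spinodal field $H_R$ by
$$
H_{\rm sp}-H_R=\begin{cases}0,&d=1,\\ |m_{\rm sp}|\ln R/(4\pi DR^2),&d=2,\\ |m_{\rm sp}|\sum_{k\ge2}(J^k)_{00},&d=3,\end{cases} \tag{7}
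$$
where the matrix powers refer to the infinite lattice. The last sum is asymptotic to $GR^{-3}$, where $G=\sum_{k\ge2}\mathcal J^{*k}(0)$. From now on,
$$
\lambda=H-H_R,\qquad w=\left(\frac{\ln R}{R^d}\right)^{4/(6-d)},\qquad z_{\rm c}=\left(\frac{d^2}{(6-d)\beta A}\right)^{4/(6-d)} . \tag{8}
$$
The symbol $\sim$ means that a ratio tends to one, and $\asymp$ means that it stays between positive constants.

**Main result.** Let $d\le3$, $R\to\infty$, and $H\to H_{\rm sp}$.

(*i*) *Unstable region.* If $L=\infty$ and $\lambda/w\to+\infty$, then
$$
\tau\sim\pi/\sqrt{b\lambda}. \tag{9}
$$

(*ii*) *Rounded region.* If $L=\infty$ and $\lambda/w$ stays in a compact subset of $(-z_{\rm c},\infty)$, then
$$
\tau\asymp w^{-1/2}. \tag{10}
$$

(*iii*) *Metastable side.* If $\limsup\lambda/w<0$ and $|\lambda|^{-1/4}\ln^3(1/|\lambda|)\le L\le\infty$, then $\ln\tau\sim\ln t_*$, where
$$
t_*=\max\left\{|\lambda|^{-1/2},\ \Gamma^{-1/(d+1)},\ (L^d\Gamma)^{-1}\right\},\qquad\Gamma=|\lambda|^{(d+2)/4}e^{-\beta F_{\rm c}}, \tag{11}
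$$
and $F_{\rm c}$ is given by Eq. (6) with $\lambda$ from Eq. (8).

For $L=\infty$, every way of taking the limit falls into one of these cases along subsequences. In particular, at $H=H_{\rm sp}$,
$$
\tau\asymp\left(\frac R{\ln R}\right)^{2/5}\ (d=1),\qquad\tau\asymp\frac R{\sqrt{\ln R}}\ (d=2),\qquad\tau\sim\frac{\pi R^{3/2}}{\sqrt{(\beta-1)G}}\ (d=3). \tag{12}
$$

## 3 The Coarse-Graining Method

Fluctuations on the scale of the force range act on the slow modes as an additional field. For $d=3$ this field is much larger than $w$, so it must be extracted accurately. We use a flow in the scale with a running counterterm, an idea taken from Polchinski's equation and its use for stochastic equations by Duch [16]. We truncate the flow so that it gives a one-sided bound even for configurations far from the metastable phase.

### 3.1 Scaled Variables

Put $\delta=H-H_{\rm sp}$ and $y=J\sigma-m_{\rm sp}+\delta$, and define $g$ and $q$ by
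$$
\tanh\beta(m_{\rm sp}+H_{\rm sp}+y)=m_{\rm sp}+g(y),\qquad q(y)=g(y)-y .
$$
Then $g$ is increasing and $q(y)=by^2+O(y^3)$. The only other zero of $q$ is $y_+>|m_{\rm sp}|$, which represents the stable phase. We have $q>0$ on $(-\infty,y_+)\setminus\{0\}$ and $q<0$ beyond $y_+$. Let $\mathrm d_z$ denote the change produced by flipping the spin at $z$. The generator $\mathcal G=\sum_zc_z\mathrm d_z$ satisfies
$$
\mathcal Gy=(J-1)y+\delta+Jq(y),\qquad4c_z=2(1-m_{\rm sp}\sigma_z)+O(|y_z|). \tag{13}
$$

Through Sec. 4.2 we assume $|\lambda|\ge cw$ and write $\mu=\sqrt{b|\lambda|}$ and $\zeta=\operatorname{sgn}\lambda$. We measure times in units of $1/\mu$ and lengths in units of $\sqrt{D/\mu}$, so the generator becomes $\mathcal L=\mathcal G/\mu$. The volume per site and the Ginzburg parameter are
$$
\nu=(\mu/D)^{d/2}R^{-d},\qquad S=\frac{\beta\mu^3}{b^2\nu}=\frac{\beta F_{\rm c}}{E_*}. \tag{14}
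$$
Thus $S\ge c\ln R$, $S=o(R^d)$, and $\mu\ge cR^{-2}$. Here and below $c$ and $C$ are positive constants independent of $R$, $H$, and $L$.

We set $\langle f,f'\rangle=\nu\sum_xf(x)f'(x)$ and $\Delta_R=(J-1)/\mu$. On smooth functions, $\Delta_R=\Delta+O(\sqrt\mu)$. We also need the small parameter $\eta=1/\ln\min(S,1/\mu)$. The notation $O^*$ will mean a bound up to a fixed power of $1/\eta$. Such a power is negligible compared with any positive power of $S$ or $1/\mu$.

The kernel $p_s=e^{(s-\mu)\Delta_R}J$ describes a symmetric random walk with steps $O(\sqrt\mu)$ and variance $O(s)$. If the scaled side $\ell$ of the system is at least one, the standard estimates
$$
p_s(x,z)\le C\nu s^{-d/2}\quad(\mu\le s\le2),\qquad
\sum_z\left|e^{s\Delta_R}(x,z)-e^{s\Delta_R}(x',z)\right|\le C\,\frac{|x-x'|+\sqrt\mu}{\sqrt s} \tag{15}
$$
hold uniformly in $R$. The first follows, as does the local limit theorem, by Fourier inversion from $J_{xz}\le CR^{-d}$ and the unscaled bound $|\hat J(k)|\le1-c\min(1,|k|^2)$. The second follows by coupling, because the step distributions from nearby sites overlap by a fixed amount.

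### 3.2 The Flow

Define an even convex function $\psi$ by $\psi(0)=0$ and
$$
\psi''(r)=\frac2{1+(|r|-1)_+^7},\qquad\text{and put}\qquad\psi_s(u)=k_s^2\,\psi(u/k_s),\quad k_s=s^{-3/10}. \tag{16}
$$
Then $\psi_s(u)=u^2$ for $|u|\le k_s$, and $|\psi_s'|\le Ck_s$ everywhere. For each spin configuration we define lattice functions $u_s$, $\mu\le s\le1$, by
$$
\partial_su_s=\Delta_Ru_s+\zeta_s+J\psi_s(u_s),\qquad u_\mu=by/\mu . \tag{17}
$$
The running field is given by
$$
\zeta_\mu=\frac{b\delta}{\mu^2},\qquad\partial_s\zeta_s=\frac2{S\nu}\sum_zp_s(x,z)^2\le Cn_s,\qquad n_s=S^{-1}s^{-3/2}. \tag{18}
$$

The field $H_R$ was chosen so that
$$
|\zeta_s-\zeta|\le CS^{-1}s^{-1/2}+o(1). \tag{19}
$$
Consider first the infinite lattice. For $d=1$, $\zeta_\mu=\zeta$ and $\zeta_1-\zeta_\mu=O(1/S)$. For $d=3$, integrating Eq. (18) to $s=\infty$ gives exactly $\zeta$. For $d=2$, Eq. (7) gives $\zeta-\zeta_\mu=\ln R/(4\pi S)$, and the local limit theorem gives $\zeta_1-\zeta_\mu\sim\ln(1/\mu)/(4\pi S)$. These differ by $o(1)$, because $\ln(1/\mu)=\ln R-\frac12\ln S+O(1)$.

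On a torus, $\sum_zp_s^2$ increases by at most $2\max p_s$ times the probability of a displacement of at least $\ell/2$. This is $O(\nu s^{1-d/2})$ and changes $\zeta_s$ by $O(1/S)$, so Eq. (19) still holds. Taking $s=\mu$ in it, we see that $|\delta|\le C\mu^{3/2}$.

We next consider linear equations $\partial_sf=\Delta_Rf+J(\kappa_sf)$ with $|\kappa_s|\le Ck_s$. Since $Ck_s\le1/\mu$, they obey the comparison principle. Their propagators from $s'$ to $s$ lie entrywise between the nonnegative symmetric matrices
$$
P^\pm_{s',s}=\exp\left[(s-s')\Delta_R\pm C(s^{7/10}-s'^{7/10})J\right].
$$
The difference $\mathrm d_zu_s$ solves such an equation. For every configuration, therefore,
$$
\mathrm d_zu_s(x)=-2\sigma_z\frac b\mu\,\rho_s(x,z),\qquad P^-_{\mu,s}J\le\rho_s\le P^+_{\mu,s}J . \tag{20}
$$
The kernel $p_s$ lies between the same bounds, whose row sums are $1+O(s^{7/10})$. Hence
$$
\rho_s\le C\nu s^{-3/2},\qquad\sum_z|\rho_s-p_s|(x,z)\le Cs^{7/10},\qquad\sum_x|\rho_s-p_s|(x,z)\le Cs^{7/10}. \tag{21}
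$$

We call a positive summable function $\varphi$ *slowly varying* if $\varphi(x')\le e^{C|x-x'|}\varphi(x)$. The exponential moments of the walk show that $J$ and $P^\pm_{s',s}$ map such a function to $(1+O(\sqrt s))\varphi$ for $s\le\eta$.

### 3.3 The Equation of Motion

The difference between the drift of $u_s$ and its deterministic flow is $\Theta_s=\mathcal Lu_s-\partial_su_s$. We prove two bounds on it, both uniform in $\mu\le s\le\eta$.

Call a configuration *regular* if $\|u_s\|_\infty\le k_s$ for all these $s$. The first bound is
$$
\|\Theta_s\|_\infty=o(1)\qquad\text{for regular configurations.} \tag{22}
$$
For the second, fix any $y_1<y_+$. Let $\hat y=|y|$ at the sites where $|u_\mu|>2k_\mu$, and $\hat y=0$ elsewhere. If $y\le y_1$ at every site and $\varphi$ is slowly varying, then
$$
\langle\varphi,\Theta_s\rangle\ge\mu^{-1}\langle\varphi,\hat y\rangle-o(1)\langle\varphi,1\rangle . \tag{23}
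$$

Applying $\mathcal L-\partial_s$ to Eq. (17) gives
$$
\partial_s\Theta_s=\Delta_R\Theta_s+J\big(\psi_s'(u_s)\Theta_s\big)+\Sigma_s,\qquad\Sigma_s=JI_s-\partial_s\zeta_s-J(\partial_s\psi_s)(u_s), \tag{24}
$$
where $I_s=\mathcal L\psi_s(u_s)-\psi_s'(u_s)\mathcal Lu_s$. Put $\xi=\min\{1,(|u_s|/k_s-1)_+\}$, so that $\psi_s''(u_s)=2+O(\xi^7)$. By Eqs. (20) and (21), $|\mathrm d_zu_s|/k_s\le C\mu^2s^{-6/5}\le Cs^{7/10}$. Taylor's formula and Eq. (21) then yield
$$
I_s(x)=\frac\beta{S\nu}\sum_z4c_z\,p_s(x,z)^2+O(n_s)\left(\xi^7+s^{7/10}\right). \tag{25}
$$
We insert $4c_z$ from Eq. (13) and apply $J$, which commutes with the matrix of entries $p_s(x,z)^2$. This replaces $\sigma$ by $m_{\rm sp}+y-\delta$. Since $1-m_{\rm sp}^2=1/\beta$ and $|y|+|\delta|\le\hat y+C\mu^{7/10}$, we obtain
$$
JI_s-\partial_s\zeta_s=O(n_s)\left(J\xi^7+s^{7/10}+(1+J)p_s\hat y\right).
$$

The last term of $\Sigma_s$ compensates the error $\xi^7$. The function $2\psi-r\psi'$ vanishes on $[-1,1]$, and its second derivative is $-r\psi'''\ge0$. Integrating twice, we find
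$$
-(\partial_s\psi_s)(u_s)=\tfrac3{10}s^{-8/5}\,(2\psi-r\psi')\big|_{r=u_s/k_s}\ge cs^{-8/5}\xi^8 .
$$
Where $\xi\ge s^{1/10}$ this exceeds $Cn_s\xi^7$, because $S\to\infty$. Elsewhere $\xi^7\le s^{7/10}$. Therefore
$$
\Sigma_s\ge-Cn_s\left(s^{7/10}+(1+J)p_s\hat y\right). \tag{26}
$$
For a regular configuration $\xi$, $\hat y$, and $(\partial_s\psi_s)(u_s)$ vanish, and $|\Sigma_s|\le Cn_ss^{7/10}$.

The initial value is $\Theta_\mu=J[b\mu^{-2}q(y)-\psi_\mu(u_\mu)]$. The bracket is $O(\mu^{1/10})$ where $|u_\mu|\le k_\mu$, and it is at least $-C\mu^{1/10}$ where $|u_\mu|\le2k_\mu$. At the remaining sites, if $y\le y_1$, it is at least $cu_\mu^2\ge c\mu^{-13/10}\hat y$. For small $|y|$ this holds because $\psi(r)/r^2\le\psi(2)/4<1$ when $|r|\ge2$. For $|y|$ bounded away from zero it holds because $q(y)\ge c$ and $\psi_\mu(u_\mu)=o(\mu^{-2})$.

We now solve Eq. (24) by Duhamel's formula. Since $\int_0^1n_ss^{7/10}ds=5/S$, Eq. (22) follows. After pairing with $\varphi$, the terms in $\hat y$ contribute at least
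$$
\left(c\mu^{-13/10}-C\int_\mu^1n_s\,ds\right)\langle\varphi,\hat y\rangle .
$$
The integral is $O(\mu^{-1/2})$, which proves Eq. (23).

## 4 Decay of the Metastable Phase

### 4.1 Subcritical Fluctuations

Consider a torus of scaled side $\ell\to\infty$ up to a scaled time $T$. Put $\mathcal N=\ell^d(1+T)$ and fix a small $\epsilon>0$. We show that the magnetization at time $T$ is at most $m_{\rm sp}+o(1)$ in each of the two cases
$$
\begin{aligned}&\zeta=-1,\quad\ln\mathcal N\le(1-\epsilon)SE_*;\\&\zeta=+1,\quad\ln\mathcal N=o(S),\quad T\le\pi-2\epsilon .\end{aligned} \tag{27}
$$
The argument is a local, stochastic version of the potential-well method of Payne and Sattinger [17]. We take $a(t)=-1$ in the first case and $a(t)=-\cot(t+\epsilon)$ in the second. In both cases $a$ is bounded and $\dot a=a^2+\zeta$. The number of sites is at most $e^{CS}$.

*The smoothed field.* For a regular configuration, Eq. (15) and Duhamel's formula on $[\eta/2,\eta]$ give
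$$
|u_\eta(x)-u_\eta(x')|\le Ck_\eta\eta^{-1/2}\left(|x-x'|+\sqrt\mu\right). \tag{28}
$$
Let $\theta$ be a fixed smooth even probability density, dilated to radius $\eta^2$. On the continuous torus define $\phi(x)=\langle\theta(x-\cdot),u_\eta\rangle$ and $v=\phi-a(t)$. Within a distance $2\eta^2$ of $x$ we have $u_\eta=\phi(x)+O(\eta^{6/5})$, and hence $u_\eta^2=\phi(x)^2+o(1)$. Equations (17), (19), and (22) now give, uniformly in space,
$$
\mathcal L\phi=\Delta\phi+\phi^2+\zeta+o(1). \tag{29}
$$

By Eq. (20), $\mathrm d_z\phi$ and its gradient are $O^*(\mu^2/S)$ in both $L^1$ and $L^\infty$. At a fixed point, their absolute values summed over $z$ are $O^*(1/\mu)$. Moreover, uniformly over $f\in L^2$ and regular configurations,
$$
\frac1\mu\sum_zc_z\left(\int f\,\mathrm d_z\phi\right)^2=\frac\beta S\left\langle4c,\big(\rho_\eta^{\mathsf T}(\theta*f)\big)^2\right\rangle\le\frac{2+o(1)}S\int f^2 . \tag{30}
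$$
To see the inequality, first replace $\rho_\eta$ by $p_\eta$, using Eq. (21) and Schur's test. The function $f_1=p_\eta(\theta*f)$ satisfies $\langle f_1,f_1\rangle\le(1+o(1))\int f^2$ by Jensen's inequality. The smoothness of $\theta$ gives $\langle1,|(1-J)f_1^2|\rangle=O^*(\sqrt\mu)\int f^2$. We may therefore replace $\sigma$ by $J\sigma=m_{\rm sp}+o(1)$ in Eq. (13), which replaces $4c$ by $2/\beta+o(1)$.

*The initial state.* By attractiveness we may start from independent spins, with their mean chosen so that $u_\mu$ has mean $a(0)$. We apply Hoeffding's inequality at all sites and at the dyadic scales $s=2^k\mu$, and use the fact that $e^{s\Delta_R}$ is a contraction. With probability $1-o(1)$,
$$
\|e^{(s-\mu)\Delta_R}u_\mu-a(0)\|_\infty\le C\mu^{1/2}s^{-3/4}\le C\mu^{1/20}k_s\qquad(\mu\le s\le\eta).
$$
By Gronwall's inequality, $u_s$ is then within $C\mu^{1/20}k_s$ of the spatially constant solution of Eq. (17) that starts at $a(0)$. That solution is $a(0)+o(1)$. We may thus assume that initially $\|u_s\|_\infty\le k_s/4$ for all $s\le\eta$, and that $v$ and $\nabla v$ are uniformly $o(1)$.

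*The local free energy.* Fix $\alpha\in(0,1)$, put $\alpha'=(1+\alpha)/2$, and let $K$ be a large constant. Choose $O(\ell^d)$ points $x_j$ on a grid of mesh at most one. Let $Q_j$ and $E_j$ be the functionals of Eq. (4), evaluated at $v$ with the weight $\chi_j=\exp[-\operatorname{dist}(x,x_j)/K]$ under each integral. We claim that $\max_jQ_j\le6\alpha^2E_*+o(1)$ implies
$$
\int\chi_j|v|^3\le\alpha'Q_j,\qquad\text{and hence}\qquad Q_j/6\le E_j\le Q_j . \tag{31}
$$
Multiply $v$ by a cutoff that equals one on a cube $B$ of side $K^{1/2}$ and falls linearly to zero over a distance $K^{1/4}$. On its support $B'$ each weight is constant up to a factor $1+O(K^{-1/2})$, and some weight is that close to one. Equation (5) therefore gives
$$
\int_B|v|^3\le\left(\alpha+O(K^{-1/4})+o(1)\right)\int_{B'}\left(|\nabla v|^2+2v^2\right).
$$
Multiplying by the value of $\chi_j$ at the center of $B$ and integrating over the center proves Eq. (31).

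Let $T_1$ be the first time at which the configuration is not regular, and $T_2$ the first time at which $\max_jQ_j\ge6\alpha^2E_*$. Regularity implies $y=o(1)$. It is therefore enough to show that $\min(T_1,T_2)>T$ with probability $1-o(1)$.

*Small scales.* Before $\min(T_1,T_2)$ we have $\|u_\eta\|_\infty\le k_\eta/4$. Otherwise Eq. (28) would give $|\phi|\ge k_\eta/8$ on a ball of radius $c\sqrt\eta$. The integral of $\phi^6$ over this ball would be at least $c\eta^{-3/10}$, contradicting the bound on $Q_j$ and the embedding $H^1\subset L^6$.

Now fix a site $x$, a time $t'\in\mu^3\mathbb N$, and a dyadic $s$. Follow $u_{t'-t}(x)$, evaluated on the configuration at time $t$, for $(t'-\eta)_+\le t\le t'-s$. Until $T_1$ its drift is $\Theta_{t'-t}=o(1)$. By Eq. (21), its martingale part has predictable quadratic variation at most $CS^{-1}s^{-1/2}$ and jumps at most $CS^{-1}s^{1/2}$. Bernstein's inequality bounds the probability that its modulus ever exceeds $k_s/8$ by $2\exp(-cS\eta^{-1/10})$. There are at most $e^{CS}$ choices of $(x,t',s)$ with $t'\le T+1$, so with probability $1-o(1)$ this happens for none of them.

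On that event, suppose that $T_1\le\min(T_2,T)$. Consider any $t'$ for which $s'=t'-T_1$ lies in $[\mu,\eta)$. The process just described starts with modulus at most $k_{s'}/4$, by the bound on $u_\eta$ or by the initial condition. Hence $\|u_{s'}\|_\infty\le k_{s'}/2+o(1)$ at time $T_1$. These values of $s'$ are spaced by $\mu^3$, and $|\partial_su_s|\le C\mu^{-2}$. The configuration is thus regular at $T_1$, which is a contradiction.

*Large scales.* The first variation of $E_j$ is $-\chi_jW$, where
$$
W=\Delta v-2v+v^2+\nabla\ln\chi_j\cdot\nabla v .
$$
Put $\mathcal D=\int\chi_jW^2$. Since $-\int\chi_jWv=Q_j-\int\chi_jv^3$, Eq. (31) and the Schwarz inequality give $\mathcal D\ge(1-\alpha')^2Q_j$. Before $\min(T_1,T_2)$, Eqs. (29) and (30) yield
$$
(\partial_t+\mathcal L)E_j\le-\mathcal D+K^{-1}\sqrt{\mathcal DQ_j}+24|a+1|E_j+o(1)(1+\mathcal D),
$$
$$
\frac S\mu\sum_zc_z(\mathrm d_zE_j)^2\le2\mathcal D+o(1)(1+\mathcal D).
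$$
Here we used the jump bounds following Eq. (29), by which the terms nonlinear in $\mathrm d_z\phi$ contribute $O^*(1/S)$. The same bounds give $S\,\mathrm d_zE_j=O^*(\mu^2)$.

Let $\gamma(t)=\alpha\exp\left(-24\int_0^t|a+1|\right)$. Expanding the exponential to second order in the jumps, we obtain
$$
(\partial_t+\mathcal L)e^{\gamma SE_j}\le\gamma Se^{\gamma SE_j}\left[-\left(1-\alpha-\frac1{K(1-\alpha')}-o(1)\right)\mathcal D+o(1)\right].
$$
For large $K$ the bracket is at most $-cE_j+o(1)$, so the right side is at most $e^{o(S)}$. Initially $E_j=o(1)$, whereas at $T_2$ some $E_j$ is at least $\alpha^2E_*$ by Eq. (31). Optional stopping and a sum over $j$ give
$$
\operatorname{Prob}\left[T_2\le\min(T_1,T)\right]\le\mathcal N\exp\left[-\gamma(T)\alpha^2SE_*+o(S)\right]. \tag{32}
$$
In the first case of Eq. (27), $\gamma=\alpha$, and we choose $\alpha^3>1-\epsilon$. In the second case $\gamma(T)$ is bounded away from zero. In both cases the probability tends to zero, as required.

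### 4.2 Nucleation

Fix $y_1\in(0,y_+)$. A *trial* is the dynamic in a cube of scaled side $\ln^2\mu$, started with all spins down and with all spins outside the cube frozen down. It *succeeds* if $y$ exceeds $y_1$ somewhere within a fixed scaled time $T$. By attractiveness, the full process dominates independent trials in disjoint space-time boxes.

We estimate the probability of success with test functions, adapting the method of Baras and Pierre [18] for deterministic blow-up. We call $\varphi(t,x)=\omega(t)^2\Phi(t,x)$ *admissible* on $[0,T]\times\mathbb R^d$ under the following conditions. The function $\omega\le1$ is piecewise $C^1$, positive on $(0,T)$, and zero at both ends. The function $\Phi$ is smooth, with $0<\Phi\le Ce^{-c|x|}$. Its time derivative and its spatial derivatives up to third order are bounded by $C\Phi$. We write
$$
\mathcal K(\varphi)=\iint\left[\frac{(\partial_t\varphi+\Delta\varphi)^2}{4\varphi}-\zeta\varphi\right],\qquad\|\varphi\|^2=\iint\varphi^2 . \tag{33}
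$$
We claim that
$$
\operatorname{Prob}[\text{success}]\ge\begin{cases}1-o(1),&\mathcal K<0,\\ \exp\left[-S\mathcal K^2/(4\|\varphi\|^2)-o(S)\right],&\mathcal K\ge0 .\end{cases} \tag{34}
$$

Center the cube at the origin of the infinite lattice. Set $s(t)=\max(\mu,\eta\omega^4)$ and $Y=\langle\varphi,u_{s(t)}\rangle$, which vanishes at $t=0$ and $t=T$. Let $M$ be the martingale part of $Y$, and $V$ its predictable quadratic variation. By Eq. (20),
$$
|\mathrm d_zY|=(2+o(1))\,b\nu\varphi(t,z)/\mu .
$$
Freezing the outside spins therefore changes the drift by only $O(\mu^{-2}e^{-c\ln^2\mu})=o(1)$.

When $s(t)>\mu$, the drift of $Y$ is otherwise
$$
\langle\partial_t\varphi,u_s\rangle+(1+\dot s)\left\langle\varphi,\Delta_Ru_s+\zeta_s+J\psi_s(u_s)\right\rangle+\langle\varphi,\Theta_s\rangle ,
$$
with $\dot s=O(\eta)$. Convexity gives $\psi_s(u)\ge2\bar uu-\bar u^2$ whenever $|\bar u|\le k_s$. We choose
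$$
\bar u=-\frac{(1+\dot s)^{-1}\partial_t\varphi+\Delta_R\varphi}{2J\varphi},
$$
which is allowed because $|\bar u|\le C/\omega\le k_s$. The terms linear in $u_s$ then cancel. By Eq. (19), $\omega^2|\zeta_s-\zeta|=o(1)$. As long as the trial has not succeeded, Eq. (23) shows that the drift is at least
$$
\zeta\langle\varphi,1\rangle-\langle J\varphi,\bar u^2\rangle+\mu^{-1}\langle\varphi,\hat y\rangle-o(1).
$$

The times at which $s(t)=\mu$ have total length $o(1)$. At those times Eq. (13), the bound $q(y)\ge cy^2$ for $y\le y_1$, and $\omega^2|\zeta_\mu|\le C$ show that the drift is at least $-C$. Let $Z$ be the integral of $\langle\varphi,\hat y\rangle$ over the other times. If the trial fails, integration of the drift gives
$$
M_T+Z/\mu\le\mathcal K(\varphi)+o(1). \tag{35}
$$
Moreover $S\dot V=\beta\langle4c,\varphi^2\rangle+o(1)$. Replacing $\sigma$ by $J\sigma$ as before, we find
$$
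2\|\varphi\|^2-CZ-o(1)\le SV_T\le C . \tag{36}
$$

Choose a constant $\gamma\ge0$ with $2\gamma\|\varphi\|^2>\mathcal K$. Multiply each flip rate by $\exp(\gamma S\,\mathrm d_zY)$ until $SV$ reaches $2\|\varphi\|^2$. Since $S\,\mathrm d_zY=O(\mu^2)$ and $V_T=O(1/S)$, Chebyshev's inequality shows that, in probability under the modified law,
$$
M_T=\gamma\min\left(SV_T,2\|\varphi\|^2\right)+o(1).
$$
In the same sense, the logarithm of the likelihood ratio is at most $\gamma^2S\|\varphi\|^2+o(S)$. On failure, Eq. (35) would force $Z=O(\mu)$, and Eqs. (35) and (36) would then give $2\gamma\|\varphi\|^2\le\mathcal K+o(1)$. The modified probability of success thus tends to one. Returning to the original law and optimizing $\gamma$ proves Eq. (34).

It remains to choose $\varphi$. For $\zeta=+1$ and any $T>\pi$, take $\omega=\sin(\pi t/T)$ and $\Phi=\exp\left(-\sqrt{1+|x|^2/K^2}\right)$. Then
$$
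\mathcal K=\frac T2\left(\frac{\pi^2}{T^2}-1+O(K^{-2})\right)\int\Phi ,
$$
which is negative for large $K$. Hence a trial of any duration $T>\pi$ succeeds with probability $1-o(1)$.

For $\zeta=-1$ we reverse the decay of a barely subcritical droplet, as is usual for gradient systems [19]. Let $v$ solve $\partial_tv=\Delta v-2v+v^2$ with $v_0=(1-\epsilon)v_{\rm c}$. The function $\Psi=-\partial_tv$ solves the linearized equation with initial value $\epsilon(1-\epsilon)v_{\rm c}^2$, so it is positive. Thus $v$ decreases to a stationary solution $0\le v_\infty<v_{\rm c}$. Green's identity gives $\int v_{\rm c}v_\infty(v_{\rm c}-v_\infty)=0$, and hence $v_\infty=0$.

By the Harnack and Schauder estimates, each derivative of $v_{\rm c}$ is bounded by a multiple of $v_{\rm c}$. Differentiating the linearized equation and using the maximum principle gives the same property for $\Psi$ on bounded time intervals. Therefore $\Phi(t)=\Psi(T-t)$ and $\omega=\min(1,t,T-t)$ define an admissible function.

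Where $\omega=1$, the integrand of $\mathcal K$ is $\Psi[(v-1)^2+1]$. On the two end intervals it is at most $C\Psi$, which contributes $O(\epsilon)$ for large $T$. Using $\int v_{\rm c}^2=2\int v_{\rm c}$, we find for large $T$
$$
\mathcal K=\int\left(\tfrac13v_0^3-v_0^2+2v_0\right)+O(\epsilon)=2E_*+O(\epsilon),\qquad\|\varphi\|^2=E(v_0)+O(\epsilon)=E_*+O(\epsilon).
$$
After renaming $\epsilon$, Eq. (34) shows that for $\zeta=-1$ and every $\epsilon>0$ there is a duration $T$ for which
$$
\operatorname{Prob}[\text{success}]\ge e^{-(1+\epsilon)SE_*}. \tag{37}
$$

### 4.3 Growth

We return to the units of Sec. 1 and consider a torus up to a time $t$ with $\ln(L^dt)=o(R^d)$. We show that $y_1$ and a velocity $c_1>0$ can be fixed so that, with probability $1-o(1)$,
$$
y_x(t')>y_1\quad\Longrightarrow\quad(J\sigma)_{x'}(t)\ge c>0\ \text{ for all }\ |x'-x|\le c_1(t-t'-1), \tag{38}
$$
simultaneously for all $x$ and $t'\le t$.

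Let $\mathcal U_t$ be the flow of $\dot y=\mathcal F(y)=-y+Jg(y)$, which preserves order. The martingale part of $y_x$ has jumps and quadratic-variation rate $O(R^{-d})$. Bernstein's and Gronwall's inequalities imply that, with probability $1-o(1)$, the process follows $\mathcal U$ to any fixed uniform accuracy on all intervals of any fixed length $t_0$. Constants above $y_+$ are strict supersolutions, and zero is stationary. For any fixed $\epsilon>0$ we may thus assume that $y\le y_++\epsilon$ at all times, and that $y\le\epsilon$ up to time $t_0$.

Fix $y_2\in(|m_{\rm sp}|,y_+)$. Choose a smooth, radially nonincreasing function that equals $y_2$ near the origin and $-1$ outside a ball. We require that it vanish on a single sphere and have positive Laplacian there. Let $\Pi$ be its dilation by a large fixed factor $r_0$. Near the sphere, $(J-1)\Pi\ge c/r_0^2$ and $Jq(\Pi)\ge0$. Elsewhere $Jq(\Pi)\ge c$ and $|(J-1)\Pi|\le C/r_0^2$. Hence $\mathcal F(\Pi)\ge c_0>0$ everywhere.

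It follows that $\Pi+c_0(1-e^{-t})$ is a subsolution, so $\mathcal U_1\Pi\ge\Pi+c_0/2$. Since $\Pi$ is Lipschitz, $y\ge\Pi(\cdot-x)$ implies that one time unit later $y\ge\Pi(\cdot-x')$ for all $|x'-x|\le c_1$. Iteration gives Eq. (38), provided that $y_x(t')>y_1$ implies $y(t')\ge\Pi(\cdot-x)$.

To verify this, let $f(r)=y_+-\mathcal U_r\min\{y(t'-t_0),y_+\}$. This function is nonnegative and bounded, and
$$
-f+cJf\le\partial_rf\le-f+\beta Jf .
$$
At $r=t_0$ it is within $C_{t_0}\epsilon$ of $y_+-y(t')$. The lower inequality gives $(J^kf(0))_x\le C_{k,t_0}(y_+-y_1+\epsilon)$ for each $k$. On any fixed ball around $x$, some $J^k$ has entries at least $cR^{-d}$. The average of $f(0)$ over that ball can therefore be made arbitrarily small by the choice of $y_1$ and $\epsilon$. The upper inequality gives
$$
f(t_0)\le Ce^{-t_0}+\sum_{k\ge1}\frac{(\beta t_0)^k}{k!}J^kf(0).
$$
We first take $t_0$ large, then truncate the series with a small remainder, and finally take $y_+-y_1$ and $\epsilon$ small. This yields $y(t')\ge y_2$ on the ball where $\Pi(\cdot-x)>-1$. Since $y\ge-1$ everywhere, Eq. (38) is proved.

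### 4.4 Finite-Range and Finite-Size Effects

If two systems are coupled by the same updates, their disagreement probabilities obey $\dot f\le\beta Jf$ wherever their interactions agree. When computing $m(t)$ for $t\to\infty$, we may therefore replace $L$ by $\min(L,\lceil10\beta t\rceil)$, with an error $o(1)$. For $\mu t\ge c$, the quantity $\mathcal N$ of Sec. 4.1 then satisfies
$$
\mathcal Ne^{-SE_*}\asymp\Gamma\,t\min(L,t)^d . \tag{39}
$$
If $\mu t$ is at least twice the duration of a trial, then $c\mathcal N/\ln^{2d}\mu=\mathcal Ne^{-o(S)}$ disjoint trials fit before time $t/2$ and within a distance $c_1t/4$ of the origin. By Eq. (38), $\tau\le t$ if one of them succeeds with probability $1-o(1)$.

*The unstable region.* Here $S/\ln R\to\infty$, so the second case of Eq. (27) gives $\mu\tau\ge\pi-2\epsilon$. A single trial at the origin succeeds by time $(\pi+\epsilon)/\mu$ with probability $1-o(1)$. The stable phase then reaches the origin in a further time $O(\mu^{-1/2}\ln^2\mu)=o(1/\mu)$. This proves Eq. (9). The lower bound also holds on any torus with $L\sqrt\mu\to\infty$.

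*The rounded region.* Suppose that $\lambda\le Cw$ and that $\tau\sqrt w\to0$ along a subsequence. We can then choose $\lambda'\to0$ with $\lambda'/w\to\infty$ and $\tau\sqrt{\lambda'}\to0$. Since the lifetime is nonincreasing in the field, this contradicts the lower bound just proved at $\lambda'$. Hence $\tau\ge cw^{-1/2}$, and the same holds on tori with $Lw^{1/4}\to\infty$.

For the upper bound it suffices, by monotonicity, to take $\lambda=-zw$ with fixed $0<z<z_{\rm c}$. At $t=C/\mu$,
$$
\ln\mathcal N\sim\frac d2\ln\frac1\mu\sim\frac{d^2}{6-d}\ln R,\qquad SE_*=\beta Az^{(6-d)/4}\ln R .
$$
By the definition of $z_{\rm c}$, the first coefficient exceeds the second. Equation (37) with small $\epsilon$ shows that some trial succeeds with probability $1-o(1)$. This proves Eq. (10).

*The metastable side.* Here $\ln t_*\asymp S$. For $t=t_*^{1+\epsilon}$ we have $\mu t\to\infty$, and the right side of Eq. (39) is at least $t_*^\epsilon$. Equation (37), applied with a sufficiently small parameter, gives $\tau\le t$.

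Now take $t=t_*^{1-\epsilon}$. If $\mu t\ge1$, the maximum in Eq. (11) is attained by its second or third entry, so the right side of Eq. (39) is at most $t_*^{-\epsilon}$. The first case of Eq. (27) then gives $\tau\ge t$. If $\mu t<1$, then $S=O(\ln R)$ and $|\lambda|\asymp w$, and the lower bound for the rounded region gives $\tau\ge c/\mu\ge ct$. Since $\epsilon$ is arbitrary, $\ln\tau\sim\ln t_*$. This completes the proof.

## 5 Summary and Discussion

We have obtained the lifetime of a WLRF Ising ferromagnet on both sides of the spinodal and across it, starting from the microscopic flip rates. The Klein–Unger barrier, Eq. (6), governs the decay all the way to the edge of the rounded region, where it is only of order $\ln R$. The last two entries in Eq. (11) are the multi-droplet and single-droplet laws described for short-range forces in Ref. [1]. Equating them locates the dynamic spinodal of a WLRF system. For $\ln R\ll\ln L\ll R^d$ it is given by
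$$
H_R-H_{\rm DSP}\sim\left(\frac{(d+1)\ln L}{\beta AR^d}\right)^{4/(6-d)} . \tag{40}
$$

Two features are missed by scaling in the variable $R^{4d/(6-d)}|H-H_{\rm sp}|$. The first is the displacement of the spinodal, Eq. (7), which diverges in that variable for $d=2$ and $d=3$. For example, let $d=3$ and $H=H_{\rm sp}-zR^{-3}$ with $0<z<|m_{\rm sp}|G$. The uncorrected theory predicts a barrier of order $R^{3/4}$, and its Ginzburg criterion is satisfied. Nevertheless, Eq. (9) shows that the phase decays in a time of order $R^{3/2}$.

The second feature is the logarithm in $w$, which comes from growth. During one relaxation time $|\lambda|^{-1/2}$, a site can be reached by the stable phase from about $|\lambda|^{-d/4}$ correlation volumes. A barrier changes the order of the lifetime only when $e^{\beta F_{\rm c}}$ outweighs this number, which happens at $\lambda\approx-z_{\rm c}w$.

Several questions remain. We have determined only the order of the lifetime in the rounded region, and only the leading behavior of its logarithm beyond that region. The proof also uses $d\le3$, both in the integrability of $n_ss^{7/10}$ and in the embedding $H^1\subset L^6$. Higher dimensions would require a more accurate flow than Eq. (17).
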